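\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\pot}{\mathfrak{p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Ham}{Ham}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Automatic continuity for actions]{Automatic continuity for actions of Hamiltonian and volume-preserving diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the simple groups of Hamiltonian, volume-preserving and contact diffeomorphisms of a manifold $M$ can act by homeomorphisms on a finite-dimensional manifold only continuously, and only trivially if its dimension is less than that of $M$. This answers Ghys's dimension question for these groups.
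\end{abstract}

\maketitle

\section{Introduction}

A group of diffeomorphisms acts on many spaces besides the manifold that defines it, such as covers, configuration spaces and bundles of jets. One would like to know that nothing wilder appears when the group is regarded as an abstract group. A basic test is a question of Ghys~\cite{Gh}: if there is a non-trivial homomorphism $\Diff_c(M) \to \Diff_c(N)$ between the identity components of the groups of compactly supported diffeomorphisms, must $\dim M \leq \dim N$? The main difficulty is that the homomorphism is not assumed to be continuous.

Mann~\cite{M15} answered the question when $\dim N = 1$, and Hurtado~\cite{Hu} answered it in general by proving that such homomorphisms are continuous. For homeomorphism groups of compact manifolds, continuity of all homomorphisms to separable groups is due to Rosendal--Solecki~\cite{RS}, Rosendal~\cite{R08} and Mann~\cite{M16}. Chen--Mann~\cite{CM} used it to describe the orbits of actions on manifolds; for actions of diffeomorphism groups by homeomorphisms, they take continuity as a hypothesis. These continuity proofs conjugate a given ball into arbitrarily small ones (in \cite{Hu}, through a theorem of Militon~\cite{Mi}), which cannot be done in a group that preserves volume. Isomorphisms between such groups were determined by Banyaga~\cite{B97}. For homomorphisms, both the continuity problem and Ghys's question have, to our knowledge, remained open, even for smooth actions.

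Let $M$ be a connected smooth manifold without boundary, of dimension $d \geq 2$. We denote by $G(M)$ one of the following simple groups of compactly supported $C^\infty$ diffeomorphisms:
\begin{itemize}
\item for a symplectic form $\omega$, the group $\Ham(M,\omega)$ if $M$ is closed, and the kernel of the Calabi homomorphism on $\Ham_c(M,\omega)$ otherwise;
\item for a volume form $\omega$ with $d \geq 3$, the kernel of the flux homomorphism on the identity component of the group of volume-preserving diffeomorphisms;
\item for a co-oriented contact structure $\xi$, the identity component of the group of contactomorphisms.
\end{itemize}
If $M$ is closed, $G(M)$ carries the $C^\infty$ topology. In general, continuity refers to $C^\infty$ convergence of the generating Hamiltonians with supports in a fixed compact set; the precise definition is in Section~\ref{s:proofs}. Our main result settles both problems, with no smoothness assumption on the action.

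\begin{theorem} \label{th:main}
Let $X$ be a locally compact, separable, metrizable space of finite covering dimension. Then every action of $G(M)$ on $X$ by homeomorphisms is continuous. Moreover, there is an equivariant map $S$ from $X$ to the finite subsets of $M$ such that, for every $x \in X$, the group $G(M \setminus S(x))$ fixes $x$ and
\[
|S(x)| \cdot \dim M \leq \dim X.
\]
\end{theorem}

The proof follows the plan of Tsankov's automatic continuity theorem for the unitary group~\cite{Ts}: obtain continuity on well-chosen subgroups, then transfer it to the whole group. As in \cite{Ts}, a diagonal argument gives control over the elements supported in one of infinitely many disjoint regions, and an auxiliary subgroup transports this control to where it is needed. Here the regions obtained in this way have tiny volume, so boundedly many of them never cover a fixed ball. The main new step is a construction with nested towers which shows that they nevertheless force continuity on certain flows. Once these flows are available, finite dimensionality confines each point of $X$ to finitely many points of $M$, and at those points the flows account for all jets.

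Theorem~\ref{th:main} also determines the actions in the critical dimension.

\begin{cor} \label{c:ghys}
Suppose that $G(M)$ acts non-trivially by homeomorphisms on a connected, second countable manifold $N$ without boundary.
\begin{enumerate}
\item We have $\dim N \geq \dim M$.
\item If the action is by $C^r$ diffeomorphisms, $1 \leq r \leq \infty$, then the homomorphism $G(M) \to \Diff^r(N)$ is continuous.
\item If $\dim N = \dim M$, there is an equivariant covering map from the complement of the fixed set onto $M$. It is a local diffeomorphism if the action is by $C^\infty$ diffeomorphisms.
\item Suppose that $M$ and $N$ are closed and of the same dimension, that both are symplectic or both carry volume forms, and that the action is by $C^\infty$ diffeomorphisms preserving $\omega_N$. Then it is lifted from $M$ through a finite covering $\pi \colon N \to M$ with $\pi^*\omega_M = c\,\omega_N$ for a constant $c$.
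\end{enumerate}
\end{cor}

The bound in (i) passes to faithful actions of any group containing $G(M)$, for example the groups of measure-preserving or symplectic homeomorphisms.

Taking $X$ countable and discrete, we see that $G(M)$ has no proper subgroup of countable index. Finite-dimensional Lie groups behave in the opposite way: Monod--Thom~\cite{MT} recently showed that every connected Lie group acts faithfully on a countable set.

\begin{remark*}
The passage to the kernels of the flux and Calabi homomorphisms is necessary. For instance, composing the Calabi homomorphism with a discontinuous additive map gives a discontinuous action of $\Ham_c(\R^{2n})$ on $\R$. We do not prove that every homomorphism from $G(M)$ to an arbitrary separable group is continuous. For general separable metrizable targets we obtain only Theorem~\ref{th:flow} below.
\end{remark*}

\section{Proofs} \label{s:proofs}

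We first fix a common language for the three geometries. A \emph{potential} is a function in the symplectic case, a $(d-2)$-form in the volume case, and a section of $TM/\xi$ in the contact case. Its vector field $V_\alpha$ is defined by $i_{V_\alpha}\omega = d\alpha$ in the first two cases, and is the contact field projecting to $\alpha$ in the third. For a connected open set $U \sub M$, let $\pot(U)$ be the space of potentials with compact support in $U$, where in the symplectic case we also require $\int \alpha\,\omega^{d/2} = 0$. The flow of $V_\alpha$ is written $\exp(t\alpha)$. A smooth path $\beta = (\beta_t)_{t \in [0,1]}$ in $\pot(U)$, with support in a fixed compact set, generates an isotopy $g^\beta_t$. We put $g^\beta = g^\beta_1$ and record that
\begin{equation} \label{eq:quot}
(g^\alpha_t)^{-1} g^\beta_t \quad \text{is generated by} \quad (g^\alpha_t)^*(\beta_t - \alpha_t).
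\end{equation}

The group $G(U)$ consists of the maps $g^\beta$. It is transitive on $U$, and it is \emph{simple} by theorems of Banyaga~\cite{B78}, Thurston (see \cite{B97}) and Rybicki~\cite{Ry} in the three cases respectively.

For compact $K \sub M$, let $\cP_K$ be the space of paths in $\pot(M)$ supported in $K$, with the $C^\infty$ topology. It is a Polish group for the product $\alpha_t + (g^\alpha_t)_*\beta_t$, and $\beta \mapsto g^\beta$ is a homomorphism. An action of $G(M)$, or a homomorphism defined on it, is called \emph{continuous} if its pull-back to each $\cP_K$ is. When $M$ is closed, $G(M)$ is a closed subgroup of $\Diff^\infty(M)$; in the symplectic case this is Ono's theorem~\cite{On}. The map $\cP_M \to G(M)$ is then open, so we recover the usual notion.

We use fragmentation in the following standard form.

\smallskip \noindent (F) \emph{Let a connected open set $U$ be covered by connected open subsets, and let $K \sub U$ be compact. There are members $U_1, \ldots, U_r$ of the cover, which may be listed in any order, such that for $\beta \in \cP_K$ near $0$ we have $g^\beta = g_1 \cdots g_r$, where $g_i \in G(U_i)$ and $g_i \to 1$ as $\beta \to 0$. In particular, the groups of the members of the cover generate $G(U)$.}

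\smallskip \noindent Indeed, split $\beta = \sum_i \beta^i$ by a partition of unity. In the symplectic case, correct the integrals by bump functions in the overlaps, using the connectedness of $U$. Put $\gamma^j = \sum_{i \leq j} \beta^i$ and $g_j = (g^{\gamma^{j-1}})^{-1} g^{\gamma^j}$, and apply \eqref{eq:quot}. The last assertion follows by subdividing the time interval.

Most of the work goes into the following statement, which does not involve $X$.

\begin{theorem} \label{th:flow}
For every non-empty connected open $U \sub M$, there is $\alpha \in \pot(U)$ with $V_\alpha \neq 0$ such that $t \mapsto \psi(\exp(t\alpha))$ is continuous for every homomorphism $\psi$ from $G(M)$ to a separable metrizable group.
\end{theorem}

We prove it first in the symplectic and volume cases. A \emph{box} is a product of bounded intervals in coordinates in which $\omega$ is standard. For a closed box $K$, let $G_K$ be the group of $\omega$-preserving diffeomorphisms supported in $K$, with zero Calabi invariant in the symplectic case. It is Polish in the $C^\infty$ topology. We need one more standard fact.

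\smallskip \noindent (L) \emph{If $K$ lies in the interior of a closed box $K'$, then every $g \in G_K$ near $1$ equals $g^\beta$ for some $\beta \in \cP_{K'}$, with $\beta \to 0$ as $g \to 1$.}

\smallskip \noindent To see this, correct the linear isotopy from $1$ to $g$ by Moser's method, and take potentials of the resulting vector fields. Both steps use only a continuous linear primitive operator for compactly supported exact forms on a box. In the symplectic case, the integrals of the potentials are made to vanish by composing with a reparametrized flow of a bump function. This does not change the endpoint, because the Calabi invariant of $g$ is zero.

Our first lemma is a local form of perfectness. For full diffeomorphism groups, sharper statements are proved in \cite{HRT} using Herman's theorem on Diophantine rotations. We derive what we need from simplicity and a telescoping identity of the kind used in \cite{BIP}. Write $[a,b] = aba^{-1}b^{-1}$.

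\begin{lemma} \label{l:perfect}
There is an integer $m$, depending only on the geometry and on $d$, with the following property. If $K$ and $K'$ are closed boxes, $K$ lies in the interior of $K'$, and $O$ is a neighborhood of $1$ in $G_{K'}$, then every element of $G_K$ near $1$ is a product of $m$ commutators of elements of $O$.
\end{lemma}

\begin{proof}
First let $K = [-1,1]^d$ and $K' = [-2,2]^d$. Let $\pot'$ be the separable Fr\'echet space of the elements of $\pot(\R^d)$ supported in $K'$. Suppose that $\sigma = \exp(\alpha)$ with $\alpha \in \pot'$, and put $s = \exp(\alpha/L)$. For $e \in G_{K'}$, put $y = \prod_{j=1}^{L-1} s^j e s^{-j}$ and $z = ey$. Then $szs^{-1} = y\sigma e \sigma^{-1}$, so
\begin{equation} \label{eq:tel}
\sigma e \sigma^{-1} = e\,[e^{-1}, y^{-1}]\,[z^{-1}, s].
\end{equation}
By taking first $L$ large and then $e$ near $1$, we can place all four entries of these commutators in any given neighborhood of $1$.

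Define $w_r \colon (\pot')^{2r} \to G_{K'}$ by $w_r(a) = \prod_{i=1}^r [\exp(a_{2i-1}), \exp(a_{2i})]$. The commutators of elements of flows generate a non-trivial normal subgroup of $G((-2,2)^d)$. By simplicity and (L), the images of the maps $w_r$ therefore cover a neighborhood of $1$ in $G_K$. Fix $r$ such that the image of $w = w_r$ meets $G_K$ in a non-meager set.

Fix $a$, let $b \to a$, and put $e_i = \exp(b_i)\exp(a_i)^{-1}$, so that $e_i \to 1$. The element $w(b)w(a)^{-1}$ is obtained from the word $\prod_i [e_{2i-1}, e_{2i}]$ by conjugating each of its $4r$ letters by a product of at most $4r$ of the fixed maps $\exp(\pm a_j)$. Apply \eqref{eq:tel} repeatedly, and move the resulting commutators to the right, which only conjugates them by elements near $1$. We find an open neighborhood $N_a$ of $a$ such that, for $b \in N_a$, the element $w(b)w(a)^{-1}$ is a product of $32r^2 + r$ commutators of elements of $O$.

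Countably many sets $N_a$ cover $(\pot')^{2r}$, so one of the analytic sets $A = w(N_a) \cap G_K$ is non-meager in $G_K$. By Pettis's theorem, $AA^{-1}$ is a neighborhood of $1$ in $G_K$. Thus $m_0 = 2(32r^2 + r)$, which does not depend on $O$, works for this pair of boxes.

In general, choose a box $K''$ strictly between $K$ and $K'$. Cover it by the cubes $\lambda(v + (-1,1)^d)$, $v \in \Z^d$, that meet it, with $\lambda$ so small that the doubled cubes $\lambda(v + [-2,2]^d)$ lie in $K'$. List the cubes by the class of $v$ modulo $5$, and decompose an element of $G_K$ near $1$ using (L) and (F). A homothety multiplies $\omega$ by a constant, so the first case applies to each factor. The doubled cubes in one class are disjoint, so their commutators can be combined. Hence $m = 5^d m_0$ works.
\end{proof}

We now describe the flow of Theorem~\ref{th:flow}. Let $B \sub U$ be an open box and write $S^1 = \R/\Z$. Polar coordinates in the first two variables give a relatively compact region $S^1 \times Y \sub B$, with coordinates $(\theta, p, w)$, in which
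\[
\omega = dp \wedge d\theta + \omega' \qquad \text{or} \qquad \omega = dp \wedge d\theta \wedge dw.
\]
Here $Y$ is an open cube centered at $0$ in $\R \times \R^{d-2}$, and $\omega'$ and $dw$ are the standard symplectic and volume forms in the variable $w$. Fix concentric closed cubes $Y_0 \subsetneq Y_1 \sub Y$. In the volume case, we identify a function $h$ with the potential $h\,dw$. In both cases, the $\theta$-component of $V_h$ is $-\partial_p h$. Extending the potential $-p$ from a neighborhood of $S^1 \times Y_1$ to an element of $\pot(B)$, we obtain a flow $R_s \in G(B)$ that acts on $S^1 \times Y_1$ by $\theta \mapsto \theta + s$.

Choose a non-zero smooth function $P(p,w)$ supported in $Y_0$. In the symplectic case, let $\iota$ be the anti-symplectic involution that fixes $\theta$ and changes the signs of $p$ and of the momenta in $w$, and require $P \circ \iota = -P$. For $f \in C^\infty(S^1)$, put
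\[
Z(f) = \exp\big(f(\theta)P\big) \in G(B), \qquad \zeta_t = \exp(tP).
\]
The flow $\zeta_t$ is non-trivial and commutes with $R_s$, and $R_s^{-1} Z(f) R_s = Z(f(\cdot + s))$. With $C = \|\partial_p P\|_\infty$, the isotopy defining $Z(f)$ changes $\theta$ by at most $C\|f\|_\infty$. Consequently,
\begin{equation} \label{eq:local}
\begin{gathered}
\text{if } C\|f\|_\infty < \eta \text{ and } f = \tilde f \text{ on } [\theta - \eta, \theta + \eta], \\
\text{then } Z(f) = Z(\tilde f) \text{ on } \{\theta\} \times Y.
\end{gathered}
\end{equation}

If $T \sub S^1$ is a finite union of disjoint closed arcs and $i \in \{0,1\}$, let $\Gamma_i(T)$ be the product of the groups $G_{J \times Y_i}$ over the arcs $J$ of $T$. In the symplectic case, every $Z(f)$ commutes with $\iota$, and conjugation by $\iota$ reverses the sign of the Calabi invariant on each box $J \times Y_0$. So in both cases we have:

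\smallskip \noindent (C) \emph{A diffeomorphism near $1$ that is supported in $T \times Y_0$ and is a limit of products of maps $Z(f)^{\pm 1}$ belongs to $\Gamma_0(T)$.}

\smallskip For a finite set $E \sub S^1$, let $E^\rho$ be its closed $\rho$-neighborhood, where $\rho$ is always less than half of the shortest gap of $E$. Let $H$ be a separable metrizable group, and let $|h|$ be the distance from $h$ to $1$ in a compatible left-invariant metric. In the next two lemmas, $\psi \colon G(B) \to H$ is any homomorphism. Any uncountable family in $H$ has two arbitrarily close members, so
\begin{equation} \label{eq:pigeon}
\text{for every } \eps > 0, \text{ there are arbitrarily small } s > 0 \text{ with } |\psi(R_s)| < \eps.
\end{equation}
The following is the diagonal argument of \cite{RS} and \cite{Ts}, applied to rotated copies of a finite set.

\begin{lemma} \label{l:full}
Let $E \sub S^1$ be finite and let $\eps, \rho > 0$. There are $s$ with $|\psi(R_s)| < \eps$ and a set $T = (E+s)^{\rho'} \sub E^\rho$ with the following property. For every $g \in \Gamma_1(T)$ near $1$, there is $g' \in G(B)$ supported in $(E^\rho \setminus T) \times Y_1$ such that $|\psi(gg')| < \eps$.
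\end{lemma}

\begin{proof}
By \eqref{eq:pigeon}, choose $s_k \downarrow 0$ with $|\psi(R_{s_k})| < \eps$, and pairwise disjoint sets $T_k = (E + s_k)^{\rho_k} \sub E^\rho \setminus E$. Choose neighborhoods $O_k$ of $1$ in $\Gamma_1(T_k)$ so small that every product $\prod_k g_k$ with $g_k \in O_k$ converges and, by (L), lies in $G(B)$. Cover $G(B)$ by sets $W_k$ whose images under $\psi$ have diameter less than $\eps$.

For some $k$, every $g \in O_k$ is the $k$th factor of such a product $\Pi_g$ belonging to $W_k$. Otherwise we could choose an exception $g_k$ for each $k$, and $\prod_k g_k$ would belong to none of the $W_k$. For this $k$, put $s = s_k$ and $T = T_k$, and define $g'$ by $gg' = \Pi_1^{-1}\Pi_g$.
\end{proof}

We remove the factor $g'$ by taking commutators, as in \cite{R08, M16}. The rotations then transport the result back to $E$, playing the part that permutation groups play in \cite{Ts}.

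\begin{lemma} \label{l:thin}
For every finite $E \sub S^1$ and $\eps > 0$, there is $\rho > 0$ such that $|\psi(g)| < \eps$ for all $g \in \Gamma_0(E^\rho)$ near $1$.
\end{lemma}

\begin{proof}
Put $\delta = \eps/(4m+4)$. Apply Lemma~\ref{l:full} twice with this constant, to obtain
\[
T'' = (E + s + s')^{\r ho''} \sub T' = (E+s)^{\rho'}, \qquad |\psi(R_s)|,\ |\psi(R_{s'})| < \delta.
\]
Let $g, h \in \Gamma_1(T'')$ be near $1$. The first application gives $g'$ supported over $S^1 \setminus T'$, and the second gives $h'$ supported over $T' \setminus T''$, with $|\psi(gg')| < \delta$ and $|\psi(hh')| < \delta$. By disjointness of supports, $[g,h] = [gg', hh']$, so $|\psi([g,h])| < 4\delta$. Applying Lemma~\ref{l:perfect} to all arcs at once, we see that $|\psi| < 4m\delta$ near $1$ in $\Gamma_0((E+s+s')^{\rho''/2})$. Conjugating by $R_{s+s'}$ proves the lemma with $\rho = \rho''/2$.
\end{proof}

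The next argument encodes a sequence of elements $\zeta_{t_n}$ in a single diffeomorphism $u$. A commutator with a rotation will recover each of them, up to an error covered by Lemma~\ref{l:thin}. The construction combines Rokhlin towers with successive conjugations in the style of Anosov--Katok~\cite{AK}.

\begin{proof}[Proof of Theorem~\ref{th:flow}]
Suppose that $\limsup_{t \to 0} |\psi(\zeta_t)| > \eps > 0$. We construct finite sets $E_n \sub S^1$, numbers $s_n, t_n$ and functions $f_n$, starting from $E_0 = \{0\}$. Put
\[
u_0 = 1, \qquad u_n = Z(f_n)u_{n-1}, \qquad \psi_n(g) = \psi(u_n^{-1} g u_n).
\]
We maintain the condition
\begin{equation} \label{eq:inv}
\limsup_{t \to 0} |\psi_n(\zeta_t)| > \eps.
\end{equation}

\emph{The towers.} At stage $n \geq 1$, choose $0 < \kappa < 1/n$ such that $\limsup_{t \to 0}|\psi_{n-1}(\zeta_t)| > \eps + 2\kappa$. Let $\rho$ be given by Lemma~\ref{l:thin} for $\psi_{n-1}$, $E_{n-1}$ and $\kappa$. Since $\psi_{n-1}$ is a conjugate of $\psi$, \eqref{eq:pigeon} gives $0 < s_n < \rho/10$ with
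\begin{equation} \label{eq:rot}
|\psi(R_{s_n})| < 1/n, \qquad |\psi_{n-1}(R_{s_n})| < 1/n.
\end{equation}
Obtain $E_n$ from $E_{n-1}$ by adding, in each complementary arc $(a,b)$, all the points $a + ks_n$ that belong to it.

Choose $\rho_1 \in (\rho/2, \rho)$ such that the boundary of $E_{n-1}^{\rho_1}$ avoids $E_n$. Apply Lemma~\ref{l:thin} again, to the points of $E_n$ outside $E_{n-1}^{\rho_1}$, and shrink the resulting arcs until they miss $E_{n-1}^{\rho_1}$. Let $T_n$ be the union of these arcs and $E_{n-1}^{\rho_1}$. Then
\begin{equation} \label{eq:thin}
|\psi_{n-1}(g)| < 2\kappa < 2/n \quad \text{for all } g \in \Gamma_0(T_n) \text{ near } 1.
\end{equation}
The set $T_n$ contains $E_{n-1}^{5s_n}$, and it contains $E_n^{3\eta_n}$ for some $0 < \eta_n < s_n$. Fix a smooth $\chi \colon [0,\infty) \to [0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. On each arc $(a,b)$ complementary to $E_{n-1}$, put
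\[
h_n(\theta) = \Big\lfloor \frac{\theta - a}{s_n} \Big\rfloor \, \chi\Big( \frac{\operatorname{dist}(\theta, E_n)}{\eta_n} \Big).
\]
This defines a smooth function on $S^1$. We take $f_n = t_n h_n$, where
\begin{equation} \label{eq:bad}
|\psi_{n-1}(\zeta_{t_n})| > \eps.
\end{equation}

By \eqref{eq:inv} at the previous stage, $t_n$ can be arbitrarily small. We choose the $t_n$ successively so small that the following hold.
\begin{itemize}
\item[(a)] $C|t_n| + C\sum_{j \geq n} \|f_j\|_\infty < \eta_n$ for every $n$.
\item[(b)] The $u_n$ converge in $C^\infty$ to a map $u$ close enough to $1$ to lie in $G(B)$.
\item[(c)] For every $n$, with $y_n = uu_{n-1}^{-1}$, the element
\[
e_n = \zeta_{t_n} R_{s_n}^{-1} y_n^{-1} R_{s_n} y_n
\]
is as close to $1$ as (C) and \eqref{eq:thin} require.
\end{itemize}
This is possible because $T_n$, $s_n$ and $h_n$ are fixed before $t_n$, and $y_n$ involves only the $f_j$ with $j \geq n$.

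\emph{The induction continues.} Let $q \in \{\theta\} \times Y_0$ with $\theta \notin T_n$, and put $k = h_n(\theta)$. By (a) and \eqref{eq:local}, $Z(f_n) = \zeta_{kt_n}$ over $[\theta - \eta_n, \theta + \eta_n]$. Thus $Z(f_n)\zeta_t q = \zeta_t Z(f_n) q$ whenever $C|t| < \eta_n$. It follows that $\zeta_{-t} Z(f_n)^{-1} \zeta_t Z(f_n)$ is supported in $T_n \times Y_0$ for these $t$, and it tends to $1$ as $t \to 0$. By (C) and \eqref{eq:thin},
\[
|\psi_n(\zeta_t)| = \big|\psi_{n-1}\big(Z(f_n)^{-1} \zeta_t Z(f_n)\big)\big| \geq |\psi_{n-1}(\zeta_t)| - 2\kappa
\]
for small $t$. This proves \eqref{eq:inv} at stage $n$.

\emph{Recovering $\zeta_{t_n}$.} Write $R = R_{s_n}$ and $y_n = vZ(f_n)$, where $v = \lim_j Z(f_j) \cdots Z(f_{n+1})$. For $j > n$, the restrictions of $E_j$ and $f_j$ to an arc complementary to $E_n$ depend, up to translation, only on the length of that arc. If $\theta \notin E_{n-1}^{2s_n}$, then $\theta$ and $\theta + s_n$ lie in the closures of consecutive such arcs of length $s_n$, so $f_j(\theta + s_n) = f_j(\theta)$. By (a) and \eqref{eq:local}, we conclude that $vR = Rv$ over the complement of $E_{n-1}^{4s_n}$.

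Let $q$, $\theta$ and $k$ be as above. Over the $\eta_n$-neighborhood of $\theta + s_n$, we have $Z(f_n) = \zeta_{(k+1)t_n}$. Therefore
\[
Z(f_n)\,\zeta_{-t_n} R q = \zeta_{kt_n} R q = R\,Z(f_n) q.
\]
The point $Z(f_n)q$ lies over the complement of $E_{n-1}^{4s_n}$, so applying $v$ gives $y_n \zeta_{-t_n} R q = R y_n q$. This says that $e_n q = q$.

Hence $e_n$ is supported in $T_n \times Y_0$, and (c) gives $|\psi_{n-1}(e_n)| < 2/n$. From $\zeta_{t_n} = e_n \cdot y_n^{-1} R^{-1} y_n \cdot R$ and $y_n u_{n-1} = u$, we obtain
\[
\psi_{n-1}(\zeta_{t_n}) = \psi_{n-1}(e_n) \cdot \psi(u)^{-1} \psi(R_{s_n})^{-1} \psi(u) \cdot \psi_{n-1}(R_{s_n}).
\]
Since $u$ does not depend on $n$, \eqref{eq:rot} shows that the right-hand side tends to $1$. This contradicts \eqref{eq:bad}, and proves the theorem in the symplectic and volume cases.

\emph{The contact case.} A transverse circle in $U$ has a neighborhood contactomorphic to $(B \times S^1, \ker(dz + \lambda))$, where $B$ is a small box of dimension $d-1$ and $d\lambda$ is its symplectic form \cite{Ge}. Each $g \in G(B)$ has a unique compactly supported lift $(y,z) \mapsto (gy, z + a_g(y))$ that preserves $dz + \lambda$. This embeds the symplectic group $G(B)$ in the contact group $G(U)$ and carries flows to flows. The lift of $\zeta_t$ is the required flow.
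\end{proof}

Fix now an action of $G(M)$ on a space $X$ as in Theorem~\ref{th:main}, and put $D = \dim X$. Call $\alpha \in \pot(M)$, and also its flow, \emph{tame} if $(t,x) \mapsto \exp(t\alpha)x$ is continuous on $\R \times X$. Tame potentials form a $G(M)$-invariant set. Through the one-point compactification, $\Homeo(X)$ is a Polish group acting continuously on $X$. By Theorem~\ref{th:flow}, every $G(U)$ therefore contains a non-trivial tame flow. By simplicity, it is generated by its tame flows.

\begin{lemma} \label{l:jets}
Let $U$ be connected and open, $p \in U$, and $k \geq 1$. The $k$-jets at $p$ of the tame elements of $\pot(U)$ span the space of all $k$-jets of potentials at $p$.
\end{lemma}

\begin{proof}
Let $J$ be the span. By transitivity, there is a tame $\alpha \in \pot(U)$ with $V_\alpha(p) \neq 0$. For $\beta \in \pot(U)$, the potentials $\exp(t\beta)^*\alpha$ are tame. Differentiating, we see that $J$ contains the jet of the Lie derivative $L_{V_\beta}\alpha$. In the symplectic and contact cases, this derivative equals $-L_{V_\alpha}\beta$. In the volume case, Cartan's formula gives
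\[
L_{V_\beta}\alpha + L_{V_\alpha}\beta = d(i_{V_\beta}\alpha + i_{V_\alpha}\beta),
\]
and the right-hand side is tame because its vector field vanishes. So in every case, $J$ contains the jet of $L_{V_\alpha}\beta$. By integrating along the flow lines of $V_\alpha$ and cutting off, we can give $L_{V_\alpha}\beta$ any germ at $p$. In the symplectic case, the integral of $\beta$ is adjusted away from $p$.
\end{proof}

The map in the next lemma is the analogue of the one in the orbit classification of Chen--Mann~\cite{CM}. We construct it before knowing that the action is continuous, by a finite version of the diagonal argument.

\begin{lemma} \label{l:support}
There is an equivariant map $S$ from $X$ to the finite subsets of $M$ such that $G(M \setminus S(x))$ fixes $x$ and $d\,|S(x)| \leq D$ for every $x$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the stabilizer of $x$, and let $U_0, \ldots, U_D$ be disjoint non-empty connected open sets. Tame flows $a_i^t$ in the groups $G(U_i)$ define a continuous action of $\R^{D+1}$ on $X$. The stabilizer of $x$ in $\R^{D+1}$ is closed. It is not discrete, as otherwise a $(D+1)$-cube would embed in $X$. Hence it contains a line: for some $(c_i) \neq 0$,
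\begin{equation} \label{eq:line}
a_0^{c_0 t} \cdots a_D^{c_D t} \in \Lambda \quad \text{for all } t.
\end{equation}

Let $\Lambda_i$ be the projection of $\Lambda \cap \prod_j G(U_j)$ to $G(U_i)$. If every $\Lambda_i$ were proper, we could choose each flow $a_i$ not contained in $\Lambda_i$, contradicting \eqref{eq:line}. So $\Lambda_i = G(U_i)$ for some $i$, and then $\Lambda \cap G(U_i)$ is normal in $G(U_i)$. It is non-trivial, by \eqref{eq:line} applied to non-trivial tame flows in $D+1$ disjoint balls inside $U_i$. By simplicity, $G(U_i) \sub \Lambda$.

Let $S(x)$ be the set of points with no connected open neighborhood $U$ such that $G(U) \sub \Lambda$. This definition is equivariant, and we have just shown that $|S(x)| \leq D$. Since $d \geq 2$, the set $M \setminus S(x)$ is connected, so (F) gives $G(M \setminus S(x)) \sub \Lambda$.

Put $l = d\,|S(x)|$. By Lemma~\ref{l:jets}, applied in disjoint balls, there are tame $\alpha_1, \ldots, \alpha_l$ whose vector fields give a basis of $\bigoplus_{p \in S(x)} T_pM$. Let
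\begin{equation} \label{eq:Psi}
\Psi(s) = \exp(s_1\alpha_1) \cdots \exp(s_l\alpha_l), \qquad s \in \R^l.
\end{equation}
By the inverse function theorem, $s \mapsto \Psi(s)S(x) = S(\Psi(s)x)$ is injective near $0$. So the continuous map $s \mapsto \Psi(s)x$ embeds an $l$-cube in $X$, and $l \leq D$.
\end{proof}

Fix $x \in X$. Let $Q_k$ be the set of maps $g^\beta$ such that the $k$-jet of $\beta_t$ vanishes on $S(x)$ for all $t$. The next lemma uses the gluing argument behind Peetre's theorem~\cite{Pe} and the work of Epstein--Thurston~\cite{ET} on natural bundles.

\begin{lemma} \label{l:flat}
For every closed neighborhood $O$ of $x$, there is $k$ such that $Q_k x \sub O$.
\end{lemma}

\begin{proof}
We may assume that $S(x) \neq \emptyset$. Adding tame potentials with disjoint supports, we obtain a tame flow $\tau_r$ whose vector field is non-zero at every point of $S(x)$. Near each $p \in S(x)$, take coordinates in which $\tau_r$ is translation at unit speed. Let $A_r$ be the union of the balls of radius $r/2$ centered at the points $\tau_r p$.

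Let $g^\beta \in Q_k$, with $\beta$ as in the definition and $k \geq 2$. Multiply $\beta$ by a rescaled cut-off function that equals $1$ within distance $r/6$ of $\tau_r S(x)$ and vanishes beyond distance $r/3$. In the symplectic case, correct the integrals with a rescaled bump function in the remaining part of $A_r$. We obtain a path $\beta^{(r)}$ in $\pot(M)$ supported in $A_r$. By Taylor's formula, its derivatives of order $j \leq k$ are $O(r^{k+1-j})$. The correction obeys the same bound, since the integrals are $O(r^{k+1+d})$ and the derivatives of a bump of integral $1$ are $O(r^{-d-j})$. Thus $\|\beta^{(r)}\|_{C^k} \to 0$ as $r \to 0$.

On $A_r$, the fields $V_{\beta_t}$ are $O(r^k)$. So for small $r$, trajectories starting near $\tau_r S(x)$ stay in the region where $\beta^{(r)} = \beta$. By \eqref{eq:quot}, $(g^\beta)^{-1} g^{\beta^{(r)}} \in G(M \setminus \tau_r S(x))$, and Lemma~\ref{l:support} gives
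\begin{equation} \label{eq:germ}
g^{\beta^{(r)}} \tau_r x = g^\beta \tau_r x.
\end{equation}

Suppose that for every $k \geq 2$, there is $b_k \in Q_k$ with $b_k x \notin O$. Choose $r_k$ decreasing so fast that the sets $A_{r_k}$ have disjoint closures and, writing $x_k = \tau_{r_k} x$ and $\gamma^k$ for the path obtained from $b_k$ with $r = r_k$,
\[
\|\gamma^k\|_{C^k} \leq 2^{-k}, \qquad g^{\gamma^k} x_k = b_k x_k \notin O.
\]
This is possible by \eqref{eq:germ}, because $b_k$ acts by a homeomorphism and $\tau_r x \to x$. The sum $\gamma = \sum_{k \text{ even}} \gamma^k$ is a smooth path in $\pot(M)$. By \eqref{eq:quot} and Lemma~\ref{l:support}, we have $g^\gamma x_k = x_k$ for odd $k$, and $g^\gamma x_k = g^{\gamma^k} x_k \notin O$ for even $k$. Since $x_k \to x$, this contradicts the continuity of $g^\gamma$ at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
In view of Lemma~\ref{l:support}, only continuity remains to be proved. Fix a compact $K \sub M$, a point $x$ with $S(x) \neq \emptyset$, and an open set $O' \ni x$. Take a compact neighborhood $O \sub O'$ of $x$, and let $k \geq 1$ be given by Lemma~\ref{l:flat}. Write $j$ for the map sending a potential to its $k$-jets at the points of $S(x)$. By Lemma~\ref{l:jets}, there are tame $\alpha_1, \ldots, \alpha_l$ such that the $j\alpha_i$ form a basis of the target of $j$. Define $\Psi$ by \eqref{eq:Psi}. The map $(s,y) \mapsto \Psi(s)y$ is continuous on $\R^l \times X$, so $\Psi(s)O \sub O'$ for $s$ near $0$.

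For a path $s(t)$ with $s(0) = 0$, the isotopy $\Psi(s(t))$ is generated by $\sum_i \dot s_i \alpha_i^{s}$, where
\[
\alpha_i^s = \big(\exp(s_1\alpha_1) \cdots \exp(s_{i-1}\alpha_{i-1})\big)_*\alpha_i.
\]
Given $\beta \in \cP_K$, consider the equation
\[
\sum_i \dot s_i \; j\big(\Psi(s)^*\alpha_i^s\big) = j\big(\Psi(s)^*\beta_t\big), \qquad s(0) = 0.
\]
For $s$ near $0$, the vectors on the left form a basis, so this is an ordinary differential equation for $s$. For $\beta$ near $0$, its solution exists on $[0,1]$, and $s(1) \to 0$ as $\beta \to 0$. By \eqref{eq:quot}, $\Psi(s(1))^{-1} g^\beta \in Q_k$. Hence, for $\beta$ near $0$,
\[
g^\beta x \in \Psi(s(1))\,O \sub O'.
\]

Points with $S(x) = \emptyset$ are fixed. So all orbit maps of $\cP_K$ are continuous at the identity, and therefore everywhere. A separately continuous action of a Polish group on a metrizable space is jointly continuous \cite[9.16]{Ke}.
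\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ghys}]
(i) If $x$ is not fixed, then $S(x) \neq \emptyset$, so $d \leq \dim N$.

(ii) By Theorem~\ref{th:main}, the homomorphism of Polish groups $\cP_K \to \Diff^r(N)$ has a closed graph, so it is continuous (see \cite{RSu}).

(iii) The set $S(x)$ has exactly one point $\pi(x)$ when $x$ is not fixed. The map $\pi$ is equivariant, hence onto. Given $p \in M$, take $\Psi$ as in the proof of Lemma~\ref{l:support}, and an open ball $\Delta \sub \R^d$ about $0$ on which $s \mapsto \Psi(s)p$ is a diffeomorphism onto an open set. For each $x \in \pi^{-1}(p)$, the map $s \mapsto \Psi(s)x$ is continuous and injective on $\Delta$, so it is an open embedding by invariance of domain. By equivariance, the images of these embeddings partition $\pi^{-1}(\Psi(\Delta)p)$. Thus $\pi$ is a covering map, and the non-trivial orbits are open.

A continuous action of a Lie group by $C^\infty$ diffeomorphisms is jointly smooth \cite{BM}. In the smooth case, the local sections of $\pi$ are therefore smooth. By equivariance, their rank is constant along each orbit. Being injective, they have rank $d$.

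(iv) Let $x$ be a point that is not fixed. The fibers of $\pi$ are discrete, so an isotopy in $G(M)$ that fixes $\pi(x)$ throughout also fixes $x$. The derivatives of such isotopies give all of $\mathrm{Sp}(d,\R)$, respectively $\mathrm{SL}(d,\R)$. Hence $\pi^*\omega_M$ and $\omega_N$ are proportional at $x$. The factor is constant on the orbit of $x$, which is a covering space of $M$. Since $N$ has finite volume, this covering has finite degree. The orbit is then compact and open, so it is all of $N$.
\end{proof}

\begin{thebibliography}{HRT13}

\bibitem[AK70]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970).

\bibitem[Ban78]{B78} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. \textbf{53} (1978).

\bibitem[Ban97]{B97} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

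\bibitem[BM45]{BM} S. Bochner and D. Montgomery, \emph{Groups of differentiable and real or complex analytic transformations}, Ann. of Math. \textbf{46} (1945).

\bibitem[BIP08]{BIP} D. Burago, S. Ivanov, and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008).

\bibitem[CM23]{CM} L. Chen and K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. \textbf{172} (2023).

\bibitem[ET79]{ET} D. B. A. Epstein and W. P. Thurston, \emph{Transformation groups and natural bundles}, Proc. London Math. Soc. \textbf{38} (1979).

\bibitem[Gei08]{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[Ghy91]{Gh} \'E. Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. \textbf{37} (1991).

\bibitem[HRT13]{HRT} S. Haller, T. Rybicki, and J. Teichmann, \emph{Smooth perfectness for the group of diffeomorphisms}, J. Geom. Mech. \textbf{5} (2013).

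\bibitem[Hur15]{Hu} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. \textbf{19} (2015).

\bibitem[Kec95]{Ke} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem[Man15]{M15} K. Mann, \emph{Homomorphisms between diffeomorphism groups}, Ergodic Theory Dynam. Systems \textbf{35} (2015).

\bibitem[Man16]{M16} K. Mann, \emph{Automatic continuity for homeomorphism groups and applications}, Geom. Topol. \textbf{20} (2016).

\bibitem[Mil13]{Mi} E. Militon, \emph{\'El\'ements de distorsion de $\Diff_0^\infty(M)$}, Bull. Soc. Math. France \textbf{141} (2013).

\bibitem[MT26]{MT} N. Monod and A. Thom, \emph{Lie groups are countably representable}, arXiv:2610.18464.

\bibitem[Ono06]{On} K. Ono, \emph{Floer--Novikov cohomology and the flux conjecture}, Geom. Funct. Anal. \textbf{16} (2006).

\bibitem[Pee59]{Pe} J. Peetre, \emph{Une caract\'erisation abstraite des op\'erateurs diff\'erentiels}, Math. Scand. \textbf{7} (1959); correction, \textbf{8} (1960).

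\bibitem[Ros08]{R08} C. Rosendal, \emph{Automatic continuity in homeomorphism groups of compact 2-manifolds}, Israel J. Math. \textbf{166} (2008).

\bibitem[RS07]{RS} C. Rosendal and S. Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. \textbf{162} (2007).

\bibitem[RS24]{RSu} C. Rosendal and L. C. Suarez, \emph{Aspects of automatic continuity}, arXiv:2406.12143.

\bibitem[Ryb10]{Ry} T. Rybicki, \emph{Commutators of contactomorphisms}, Adv. Math. \textbf{225} (2010).

\bibitem[Tsa13]{Ts} T. Tsankov, \emph{Automatic continuity for the unitary group}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\end{thebibliography}
\end{document}
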